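\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cK}{{\cal K}}
\newcommand{\cU}{{\cal U}}
\newcommand{\Top}{{\rm Top}}
\newcommand{\Lab}{{\rm Lab}}
\newcommand{\Par}{{\rm Par}}
\newcommand{\wo}{{\rm wo}}
\newcommand{\Proof}{\noindent{\sc Proof}\hspace{0.2in}}
\newcommand{\eop}[1]{\hfill$\blacksquare_{\ref{#1}}$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{context}[theorem]{Context}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{example}[theorem]{Example}
\newtheorem{discussion}[theorem]{Discussion}

\title{Abstract Elementary Classes with $\lambda^+$ Models in Every $\lambda$,\\
and the Main Gap Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
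\maketitle

\begin{abstract}
We construct in ZFC an abstract elementary class with amalgamation which has
exactly $\lambda^+$ models in every infinite cardinal $\lambda$. The same
method shows that Shelah's main gap conjecture for abstract elementary classes
fails under GCH, and that the number of models can decrease above the Hanf
number. The conjecture turns out to be independent of ZFC.
\end{abstract}

\section{Introduction}

Our subject is $I(\lambda,\cK)$, the number of isomorphism types of models of
cardinality $\lambda$ in an abstract elementary class (AEC) $\cK$. The first
test for a classification theory beyond first order logic was categoricity.
It was treated for $L_{\kappa,\omega}$ with $\kappa$ compact in \cite{MS}, and
with $\kappa$ measurable in \cite{KS} and \cite{Sh472}; the last paper develops
its tools with the full classification problem in view. Eventual categoricity
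for all AECs was proved from large cardinals in \cite{SV}, and a proof in ZFC
is given in the recent preprint \cite{O2}.

The next test is the main gap. A complete countable first order theory either
has $2^\lambda$ models in every uncountable $\lambda$, or has fewer than
$\beth_{\omega_1}(|\alpha|+\aleph_0)$ models in each $\aleph_\alpha$. Moreover
its number of uncountable models is non-decreasing, as Morley had conjectured.
Both theorems are in \cite{Shc}. For an AEC $\cK$, Shelah conjectured the
following (see the introduction of \cite{GL}, and \cite[\S0]{Sh893} for an
eventual version).

\begin{description}
\item[(MG)] Let $\delta=(2^{LS(\cK)})^+$. If $1\le I(\lambda,\cK)<2^\lambda$
for some $\lambda>\beth_\delta$, then
$I(\aleph_\alpha,\cK)\le\beth_\delta(|\alpha|+\aleph_0)$ for every $\alpha$.
\end{description}

Main gap theorems are known for excellent classes \cite{GH} and in homogeneous
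model theory \cite{HySh}, \cite{GL}. A first dichotomy for arbitrary AECs is
proved in \cite{Sh893}. We show that AECs do not pass this second test. Let
$\delta_*$ be the first fixed point of the beth function.

\begin{description}
\item[(A)] There is an AEC with $I(\lambda,\cK)=\lambda^+$ for every infinite
$\lambda$. More generally, the number of \emph{well ordered} models of any
sentence of $L_{\omega_1,\omega}$, increased by $\lambda^+$, is the spectrum of
an AEC (\ref{universal}, \ref{plus}).
\item[(B)] (MG) fails as soon as
$2^{\aleph_\alpha}>\beth_{\delta_*+2}(|\alpha|)$ for one $\alpha\ge\delta_*$;
in particular it fails under GCH. Thus it can hold only if the maximal number
of models itself obeys a bound of the conjectured kind. This does happen in
some models of set theory, and (MG) is independent of ZFC (\ref{independent}).
\item[(C)] The dichotomy is not saved by allowing an arbitrary ordinal $\delta$
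and looking only at large enough cardinals: that version fails if
$2^\kappa=\kappa^{++}$ for all regular $\kappa$ (\ref{weak}).
\item[(D)] In ZFC, Morley's conjecture fails for AECs above the Hanf number:
for $\mu=2^{\delta_*}$ there is an AEC with $I(\mu,\cK)=2^\mu$ and
$I(\mu^+,\cK)\le\mu$ (\ref{drop}).
\end{description}

All our classes have a countable vocabulary and L\"owenheim--Skolem number
$\aleph_0$, and are ordered by the substructure relation. They have
amalgamation, joint embedding and no maximal models, and they are tame and
stable in every infinite cardinal. So the usual hypotheses of the subject do
not help.

The well orderings have $\lambda^+$ isomorphism types in each $\lambda$, but
are not closed under unions of chains. We store an ordering in a model so that
its ill-founded part leaves no trace. The information about a point is kept in
towers of torsors over an abelian $p$-group, and a tower remembers an element
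of the group only modulo the divisible subgroup. When a union of a chain
creates a descending sequence below the point, the relevant elements become
divisible and the towers become trivial. The union is then the model attached
to the well-founded part of the ordering.

Torsors with no named origin are used to hide information in \cite{HaSh}, and
again in \cite{O1}. The latter gives, under CH, an AEC without amalgamation
which is eventually categorical but not categorical at the Hanf number; so
there the spectrum drops, under CH, from the Hanf number itself. Our groups are
simply presented groups built on decreasing sequences, like those of Walker
\cite{Wa}, and Claim \ref{towers} is a concrete form of a standard computation
of $\varprojlim^1$. That an ill-founded part may collapse and leave only an
ordinal as invariant is familiar from the pseudo-elementary classes with
$\aleph_1$ countable models due to H.~Friedman and to Kunen.

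Section two introduces the towers, section three builds the classes, and
section four counts their models and states what remains open.

For AECs and Galois types see \cite{Ba}; as usual $LS(\cK)$ is at least the
size of the vocabulary. The letter $\lambda$ denotes an infinite cardinal. For
structures, $M\subseteq M'$ means that $M$ is a substructure of $M'$. We write
$X\prec H(\chi)$ with $\chi$ a large enough regular cardinal. We work in ZFC
unless a further hypothesis is stated.

\section{Forgetting the divisible part}

\begin{context}
{\rm We fix a prime $p$, and \emph{group} means abelian $p$-group. The largest
divisible subgroup of $A$ is $D(A)$, and $\bar A=A/D(A)$. The group $D(A)$ is a
direct sum of copies of $\mathbb Z(p^\infty)$; their number is $d(A)$. We call
$A$ \emph{reduced} if $D(A)=0$.}
\end{context}

We use the following standard facts; see \cite{Fu}.

\begin{fact}\label{groups}
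\begin{enumerate}
\item $u\in D(A)$ iff there are $a_n\in A$ $(n<\omega)$ with $a_0=u$ and
$pa_{n+1}=a_n$.
\item A divisible subgroup $D$ of $A$ is a direct summand. Hence the natural map
$\bar A\to\overline{A/D}$ is an isomorphism. Also, if $d(A)=d(B)$, then every
isomorphism $\bar A\to\bar B$ lifts to an isomorphism $A\to B$.
\item Every group embeds into a divisible group.
\end{enumerate}
\end{fact}

An inclusion $A\subseteq B$ induces a map $\bar A\to\bar B$, which need not be
injective. The construction rests on this.

\begin{definition}\label{deftower}
{\rm Let $A$ be a group.
\begin{enumerate}
\item $P_n(A)$ is the group of pairs $(a,b)$, where $a\in A$ and
$b=\langle b_k:k<\omega\rangle$ is a finitely supported sequence from $A$ with
$b_k=0$ for $k<n$. Define $\pi:P_{n+1}(A)\to P_n(A)$ by $\pi(a,b)=(pa,b)$. For
$u\in A$ let
\[
T^u_n(A)=\Big\{(a,b)\in P_n(A):\ p^na+\sum_k b_k=u\Big\},
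\qquad G_n(A)=T^0_n(A).
\]
So $T^u_n(A)$ is a coset of the subgroup $G_n(A)$; it is nonempty, as we can
take $a=0$, $b_n=u$ and the other $b_k$ zero. Also $\pi$ maps $T^u_{n+1}(A)$
into $T^u_n(A)$.
\item An \emph{$A$-tower} $T$ consists of nonempty sets $T_n$ $(n<\omega)$, a
simply transitive action of $G_n(A)$ on each $T_n$, and maps
$\pi:T_{n+1}\to T_n$ satisfying $\pi(t+g)=\pi(t)+\pi(g)$. For example
$T^u(A)=\langle T^u_n(A):n<\omega\rangle$ is an $A$-tower. A \emph{thread} of
$T$ is a sequence $t_n\in T_n$ with $\pi(t_{n+1})=t_n$.
\item If $A\subseteq B$, an \emph{embedding} of an $A$-tower into a $B$-tower is
a sequence of maps between their levels which commute with $\pi$ and with the
actions of the groups $G_n(A)$. Such maps are injective. When $A=B$ they are
bijective, and we speak of an \emph{isomorphism}.
\item An $A$-tower is \emph{standard} if it is isomorphic to some $T^u(A)$. Its
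\emph{value} is then $u+D(A)\in\bar A$.
\end{enumerate}}
\end{definition}

\begin{claim}\label{towers}
\begin{enumerate}
\item The threads of $T^u(A)$ are the sequences
$\langle(a_n,0):n<\omega\rangle$ with $a_0=u$ and $pa_{n+1}=a_n$.
\item $T^u(A)\cong T^v(A)$ iff $u-v\in D(A)$. So the value of a standard tower
is well defined, and determines it up to isomorphism.
\item Let $A\subseteq B$, and let $h'$, $h''$ embed an $A$-tower $T$ into
$B$-towers $T'$, $T''$. Then there is an isomorphism $j:T'\to T''$ with
$jh'=h''$. In particular, if $T$ is standard then so is $T'$, and the value of
$T'$ is the image in $\bar B$ of the value of $T$.
\end{enumerate}
\end{claim}

\Proof 1) Along a thread the second coordinate $b$ is constant. For every $n$
it vanishes below $n$, so it is zero. The rest is the definition.

2) An equivariant map $T^u_n(A)\to T^v_n(A)$ is the translation by some
$e_n\in T^{v-u}_n(A)$. These translations commute with $\pi$ iff
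$\langle e_n:n<\omega\rangle$ is a thread. Now use part (1) and
\ref{groups}(1).

3) Put $j(h'(t)+g)=h''(t)+g$ for $t\in T_n$ and $g\in G_n(B)$. Two elements of
$T_n$ differ by an element of $G_n(A)$, so this is well defined. It is
equivariant and commutes with $\pi$. For the last sentence, if $T\cong T^u(A)$
take $T''=T^u(B)$.
\eop{towers}

\begin{definition}\label{defmodel}
{\rm Fix a nonempty countable set $\Sigma$ of symbols $s$, with arities
$k(s)\ge1$.
\begin{enumerate}
\item A \emph{system} is $V=(N,Z,A,\langle f_s:s\in\Sigma\rangle)$, where
$\emptyset\ne Z\subseteq N$, $A$ is a group, and $f_s:N^{k(s)}\to\bar A$.
\item $V\le V'$ means that $N\subseteq N'$, $Z=Z'\cap N$, $A$ is a subgroup of
$A'$, and for $\bar x$ from $N$ the element $f'_s(\bar x)$ is the image of
$f_s(\bar x)$ under $\bar A\to\bar A'$.
\item A \emph{model of $V$} is a structure $M$ whose universe is the disjoint
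union of $N$, $A$ and the levels of standard $A$-towers $T(s,\bar x)$, one for
each $s\in\Sigma$ and $\bar x\in N^{k(s)}$, where $T(s,\bar x)$ has value
$f_s(\bar x)$. Its relations are:
\begin{itemize}
\item the sets $N$, $Z$, $A$ and the graphs of addition and of $\pi$;
\item for each $s$ and $n$, the relation ``$t\in T_n(s,\bar x)$'';
\item for each $n$ and $m$, the relation of $t,t',a,b_n,\dots,b_{n+m}$ saying
that $t$ lies in level $n$ of a tower, $(a,b)\in G_n(A)$ and $t'=t+(a,b)$,
where the remaining $b_k$ are taken to be zero.
\end{itemize}
\item A \emph{$\Sigma$-model} is a model of some system. It is \emph{blank} if
its group is divisible.
\end{enumerate}}
\end{definition}

The vocabulary is countable and relational. The functions $f_s$ are not in it,
but by \ref{towers}(2) a $\Sigma$-model $M$ determines its system, which we call
$V(M)$. For $\Sigma$-models, $M\subseteq M'$ says exactly that $N\subseteq N'$,
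$Z=Z'\cap N$, $A$ is a subgroup of $A'$, and the inclusion map embeds each tower
of $M$ into the tower of $M'$ with the same index.

\begin{claim}\label{models}
\begin{enumerate}
\item Every system has a model, of cardinality $|N|+|A|+\aleph_0$. Also
$M\cong M'$ iff $V(M)\cong V(M')$.
\item If $M\subseteq M'$ are $\Sigma$-models then $V(M)\le V(M')$.
\item The union of an increasing chain of $\Sigma$-models is a $\Sigma$-model.
\item If $M\in X\prec H(\chi)$ is a $\Sigma$-model then so is $M\cap X$. The
natural map identifies $\overline{A\cap X}$ with $\bar A\cap X$, and the
functions of $V(M\cap X)$ are then the restrictions of the $f_s$.
\end{enumerate}
\end{claim}

\Proof 1), 2) By \ref{towers}(2) and \ref{towers}(3) respectively.

3) If $A=\bigcup_iA_i$ then $G_n(A)=\bigcup_iG_n(A_i)$. So the union of the
towers with a given index is an $A$-tower. It contains a standard $A_i$-tower
for some $i$, hence is standard by \ref{towers}(3).

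4) By \ref{groups}(1) and elementarity, $D(A\cap X)=D(A)\cap X$. For $\bar x$
from $N\cap X$ we can find in $X$ an element $u$ and an isomorphism
$T(s,\bar x)\to T^u(A)$. It maps the trace of $T(s,\bar x)$ on $X$ onto
$T^u(A\cap X)$.
\eop{models}

\begin{definition}
{\rm An AEC is \emph{tidy} if it has a countable vocabulary and
L\"owenheim--Skolem number $\aleph_0$, is ordered by $\subseteq$, has
amalgamation, joint embedding and no maximal models, and satisfies:
\begin{description}
\item[(stability)] there are at most $\|M\|$ Galois types of elements over each
model $M$;
\item[(tameness)] distinct Galois types of elements over $M$ have distinct
restrictions to some countable submodel of $M$ in the class.
\end{description}}
\end{definition}

\begin{claim}\label{tidy}
Let $\cK$ be a class of $\Sigma$-models which is closed under isomorphisms and
unions of chains and contains all blank models. Suppose that every subset $Y$
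of an $M\in\cK$ is contained in some $M_0\subseteq M$ with $M_0\in\cK$ and
$\|M_0\|\le|Y|+\aleph_0$. Then $(\cK,\subseteq)$ is a tidy AEC.
\end{claim}

\Proof Coherence and smoothness are automatic for $\subseteq$, so we have an
AEC. By the \emph{base} of a model we mean $(N,Z,A)$. We first check:

\begin{description}
\item[$(*)$] Let $M\subseteq M_1,M_2$ and let $M'$ be blank. Suppose $h_1,h_2$
embed the bases of $M_1,M_2$ into the base of $M'$, and agree on the base of
$M$. Then they extend to embeddings $M_i\to M'$ which agree on $M$.
\end{description}

Map each tower $T(s,\bar x)$ of $M_i$ isomorphically onto some $T^u(A_i)$, then
by $h_i$ into $T^{h_i(u)}(A')$, and then isomorphically onto the tower
$T(s,h_i(\bar x))$ of $M'$. The last step is possible because $\bar A'=0$.
When $\bar x$ is from $N$, begin with one isomorphism of the tower of $M$ onto
some $T^u(A)$, extend it to the towers of $M_1$ and $M_2$ by \ref{towers}(3),
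and use the same last step for $i=1,2$. This proves $(*)$.

Bases can be amalgamated: take the pushouts of the sets and of the groups, and
embed the resulting group into a divisible one. So $(*)$ gives amalgamation.
The same extension of maps from bases to towers gives joint embedding, and
shows that every model has a proper blank extension.

Now fix $M\in\cK$. Every Galois type over $M$ is realized by an element $e$ of
a blank extension $M_1$. We attach to $e$ a finite tuple from the base of
$M_1$, its \emph{code}; trailing zeros of a sequence $b$ are ignored.

\begin{description}
\item[(a)] If $e\in N_1\cup A_1$, the code is $e$.
\item[(b)] If $e\in T_n(s,\bar x)$ with $\bar x$ from $N$, write $e=t+(a,b)$,
where $t\in T_n(s,\bar x)\cap M$ is a point chosen in advance. The code is
$(\bar x,a,b)$.
\item[(c)] If $e\in T_n(s,\bar x)$ with $\bar x$ not from $N$, choose a thread
$\langle t_k:k<\omega\rangle$ of this tower and write $e=t_n+(a,b)$. The code
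is $(\bar x,b)$. By \ref{towers}(1) a thread exists, and $b$ does not depend on
its choice.
\end{description}

Call $e_1\in M_1$ and $e_2\in M_2$ \emph{similar over $M$} if they fall under
the same case, with the same $n$ and $s$, and their codes have the same
quantifier free type over $N\cup A$ in the bases, with the group operations
regarded as functions. Embeddings over $M$ between blank models preserve codes.
Hence elements with the same Galois type are similar.

Conversely let $e_1,e_2$ be similar. Amalgamate the bases over the part
generated by $N\cup A$ and the common code, and apply $(*)$. In cases (a) and
(b) we get $h_1(e_1)=h_2(e_2)$. In case (c) the two images lie in the same
tower and have the same code. So $h_1(e_1)=h_2(e_2)+(a,0)$ for some $a\in A'$
with $p^na=0$. As $A'$ is divisible, $(a,0)$ is the $n$-th term of a thread of
$T^0(A')$. On the tower containing $e_2$, which is disjoint from $M$, follow
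$h_2$ by the translation by this thread. Now $h_1(e_1)=h_2(e_2)$. Thus
similarity is equality of Galois types.

The quantifier free type over $A$ of a $k$-tuple $\bar c$ of group elements is
determined by the finitely generated subgroup
$\{\bar m\in\mathbb Z^k:\bar m\cdot\bar c\in A\}$ of $\mathbb Z^k$, together
with the values $\bar m\cdot\bar c$ at its generators. So there are at most
$\|M\|$ similarity classes, which gives stability. Finally suppose $e_1,e_2$
are not similar over $M$. Take a countable $M_0\subseteq M$ in $\cK$ which
contains the relevant points $t$ from (b), the entries of the two codes that
lie in $M$, and the parameters of a quantifier free formula separating the
codes, if there is one. Over $M_0$ we get the same cases and the same codes, so
$e_1,e_2$ are not similar over $M_0$. This gives tameness.
\eop{tidy}

\section{Classes which code well orderings}

In this section we turn a class of ordered structures into an AEC which sees
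only its well ordered members. Section four uses nothing from here except
\ref{graded} and \ref{repr}.

\begin{definition}\label{graded}
{\rm Let $\sigma$ be a countable relational vocabulary, with all arities
positive, containing a binary symbol $\ge$ and a unary symbol $\Top$.
\begin{enumerate}
\item A (nonempty) $\sigma$-structure $Z$ is \emph{graded} if $\ge$ is a linear
order on a subset $\Gamma$ of $Z$, possibly empty; the first entry of every
tuple in every relation lies in $\Gamma$; and $\Top$ holds at most of the
greatest element of $\Gamma$.
\item $Z$ is \emph{closed} if $\Top$ is nonempty, and \emph{open} otherwise. It
is \emph{well ordered} if $\Gamma$ is.
\item For an initial segment $\Delta$ of $\Gamma$, the \emph{truncation}
$Z|\Delta$ has the same universe as $Z$, and keeps just those tuples of the
relations whose first entry is in $\Delta$.
\item A class $\cU$ of graded structures is \emph{admissible} if it is defined
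by a sentence of $L_{\omega_1,\omega}$, is closed under truncations and under
unions of chains, and contains all structures whose relations are empty.
\item $o_\cU(\lambda)$ is the number of isomorphism types of open well ordered
$Z\in\cU$ with $|Z|\le\lambda$, and $c_\cU(\lambda)$ is the number of
isomorphism types of closed well ordered $Z\in\cU$ with $|Z|+\aleph_0=\lambda$.
\end{enumerate}}
\end{definition}

\begin{theorem}\label{repr}
For every admissible class $\cU$ there is a tidy AEC $\cK_\cU$ such that
\[
I(\lambda,\cK_\cU)=o_\cU(\lambda)+c_\cU(\lambda)\quad\mbox{ for every }\lambda.
\]
\end{theorem}

We need a group in which an element attached to $\gamma\in\Gamma$ is in the
divisible part exactly when there is an infinite descending sequence below
$\gamma$. It will be generated by a forest of decreasing sequences. The forest
is arranged so that, after a truncation, what is left has the same form with
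more roots.

\begin{definition}\label{scaffold}
{\rm A \emph{scaffold} $S$ over a graded structure $Z$ consists of a set
$N\supseteq Z$; a set $L\subseteq N$ of \emph{live} elements, with
$L\cap Z=\Gamma$; a \emph{label} function $\ell:L\to\Gamma$ which is the
identity on $\Gamma$; and a \emph{parent} function $q:L\setminus\Gamma\to N$.
We require:
\begin{description}
\item[(a)] $c\mapsto(q(c),\ell(c))$ is a bijection from $L\setminus\Gamma$ onto
\[
\{(x,\gamma)\in N\times\Gamma:\ x\notin L\mbox{ or }\gamma<\ell(x)\};
\]
\item[(b)] from any $c\in L$, finitely many applications of $q$ lead to a
\emph{root}, that is, to an element of $\Gamma\cup(N\setminus L)$.
\end{description}
We put $\nu(S)=|N\setminus(Z\cup L)|$. For an initial segment $\Delta$ of
$\Gamma$, we obtain $S|\Delta$ by replacing $Z$ by $Z|\Delta$ and $L$ by
$\ell^{-1}(\Delta)$, restricting $\ell$ and $q$, and keeping $N$.}
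\end{definition}

By (a) and (b), the elements of $L\setminus\Gamma$ correspond bijectively to
the pairs consisting of a root $r$ and a nonempty finite strictly decreasing
sequence from $\Gamma$, which has to start below $r$ when $r\in\Gamma$. Hence
for every $Z$ and every cardinal $\nu\ge0$ there is a scaffold over $Z$ with
$\nu(S)=\nu$. It is unique up to isomorphism over $Z$, and
$|N|+\aleph_0=|Z|+\nu+\aleph_0$.

The truncation $S|\Delta$ is a scaffold over $Z|\Delta$. For (a), note that if
$x\in L$ and $\ell(x)\notin\Delta$, then every $\gamma\in\Delta$ is below
$\ell(x)$. Clause (b) holds since every root of $S$ is a root of $S|\Delta$.

We regard a scaffold as a relational structure on $N$. Its relations are those
of $Z$ together with
\[
\Lab(c,\gamma)\iff\Lab^{-1}(\gamma,c)\iff\ell(c)=\gamma,
\qquad \Par(c,x)\iff q(c)=x.
\]
In all these relations the first entry is live. Passing to $S|\Delta$ keeps
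exactly the tuples whose first entry stays live.

\begin{definition}
{\rm $H(S)$ is the abelian group with generators $[c]$ $(c\in N)$ and relations
\[
[c]=0\ \ (c\notin L),\qquad p[c]=0\ \ (c\in\Gamma),\qquad
p[c]=[q(c)]\ \ (c\in L\setminus\Gamma).
\]
By \ref{scaffold}(b) it is a $p$-group.}
\end{definition}

\begin{claim}\label{H}
\begin{enumerate}
\item Every element of $H(S)$ is uniquely a finite sum $\sum_{c\in L}n_c[c]$
with $0\le n_c<p$. In particular $[c]\ne0$ iff $c\in L$.
\item For an initial segment $\Delta$ of $\Gamma$, the map $[c]\mapsto[c]$
defines an epimorphism $H(S)\to H(S|\Delta)$. Its kernel is generated by the
$[c]$ with $c\in L$ and $\ell(c)\notin\Delta$.
\item If $W$ is the largest well ordered initial segment of $\Gamma$, then the
kernel of $H(S)\to H(S|W)$ is $D(H(S))$.
\end{enumerate}
\end{claim}

\Proof 1) Consider the finite sets $F\subseteq L$ which contain every live
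parent of their elements. By \ref{scaffold}(b) every finite subset of $L$ lies
in such a set. Let $H_F$ be presented by the generators $[c]$, $c\in F$, and
their relations, reading $[x]$ as $0$ for $x\notin L$. A live parent has a
greater label than its child. So the relation matrix is square and triangular
with $p$ on the diagonal, and $|H_F|=p^{|F|}$. Dividing coefficients by $p$ and
carrying to the parent, in increasing order of labels, we bring every element
of $H_F$ to the stated form. By counting, this form is unique. Finally $H(S)$
is the direct limit of the groups $H_F$.

2) Add the relations $[c]=0$ for $\ell(c)\notin\Delta$. The old relation for
such a $c$ becomes redundant, since its parent, if it has one, is not live in
$S|\Delta$. What remains is the presentation of $H(S|\Delta)$.

3) If $\ell(c)\notin W$, there is $\gamma<\ell(c)$ outside $W$. By
\ref{scaffold}(a) some $c'$ has parent $c$ and label $\gamma$, so $[c]=p[c']$.
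Hence the kernel is divisible, and it remains to see that $H(S|W)$ is reduced.
Identify $W$ with an ordinal $\beta$. For $\xi\le\beta$ let $H_\xi$ be the
subgroup of $H(S|W)$ generated by the $[c]$ with $\xi\le\ell(c)<\beta$. Its
elements are those whose expression from (1) uses only labels $\ge\xi$.
Therefore $H_\xi=\bigcap_{\eta<\xi}H_\eta$ for limit $\xi$. Also
$pH_\xi\subseteq H_{\xi+1}$ for $\xi<\beta$. By induction a divisible subgroup
lies in every $H_\xi$, and $H_\beta=0$.
\eop{H}

\begin{construction}\label{class}
{\rm Let $\cU$ be admissible. Let $\Sigma$ consist of the relation symbols of
scaffolds and one further unary symbol $g$. A system $V=(N,Z,A,\langle
f_s:s\in\Sigma\rangle)$ is \emph{represented} by $S$ if:
\begin{description}
\item[(i)] $S$ is a scaffold with universe $N$, over a well ordered member of
$\cU$ with universe $Z$;
\item[(ii)] $[c]\mapsto f_g(c)$ defines an isomorphism from $H(S)$ onto
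$\bar A$;
\item[(iii)] for each relation $R$ of $S$,
\[
f_R(x,\bar y)=\begin{cases}f_g(x)&\mbox{if }R(x,\bar y)\mbox{ holds in }S,\\
0&\mbox{otherwise;}\end{cases}
\]
\item[(iv)] if $Z$ is closed, then $\nu(S)=0$ and $d(A)=0$.
\end{description}
Let $\cK_\cU$ be the class of $\Sigma$-models $M$ such that $V(M)$ is
represented by some scaffold.}
\end{construction}

The system determines the scaffold: by \ref{H}(1), $c$ is live iff
$f_g(c)\ne0$, and $R(x,\bar y)$ holds iff $f_R(x,\bar y)\ne0$. We identify
$\bar A$ with $H(S)$ by (ii).

\begin{claim}\label{extension}
Let $V\le V'$ be represented by $S$ and $S'$. Then $\Delta=\Gamma'\cap N$ is an
initial segment of $\Gamma$, and the substructure of $S'$ with universe $N$ is
$S|\Delta$. Moreover $L'\cap N=\ell^{-1}(\Delta)$.
\end{claim}

\Proof Let $x\in L'\cap N$. The image $f'_g(x)$ of $f_g(x)$ is nonzero, so
$x\in L$. For $\bar y$ from $N$, the image of $f_R(x,\bar y)$ is $f'_g(x)$ if
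$R(x,\bar y)$ holds in $S$, and is $0$ otherwise. Hence
\begin{description}
\item[$(*)$] if $x\in L'\cap N$ and $\bar y$ is from $N$, then $R(x,\bar y)$
holds in $S$ iff it holds in $S'$.
\end{description}
We have $\Delta=L'\cap Z\subseteq L\cap Z=\Gamma$. By $(*)$ for the relation
$\ge$, it is an initial segment of $\Gamma$. If $c\in L'\cap N$, then
$\Lab(c,\ell(c))$ holds in $S'$, so $\ell(c)\in\Delta$. Conversely, if $c\in L$
and $\ell(c)\in\Delta$, then $\Lab^{-1}(\ell(c),c)$ holds in $S'$, so $c\in L'$.
Thus $L'\cap N=\ell^{-1}(\Delta)$. Every tuple in a relation of $S'$ begins with
an element of $L'$, so $(*)$ finishes the proof.
\eop{extension}

\begin{claim}\label{unions}
$\cK_\cU$ is closed under unions of chains.
\end{claim}

\Proof Let $\langle M_i:i<\theta\rangle$ be an increasing chain in $\cK_\cU$,
with $V(M_i)$ represented by $S_i$. By \ref{models} its union $M$ is a
$\Sigma$-model, and $V(M_i)\le V(M)$ for each $i$. Write $N,Z,A,f_s$ for the
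components of $V(M)$.

\smallskip\noindent\emph{The scaffold.} By \ref{extension}, the sets
$\Gamma_j\cap N_i$ $(j\ge i)$ form a decreasing sequence of initial segments of
$\Gamma_i$. Let $\Gamma^*_i$ be their intersection and let
$S^*_i=S_i|\Gamma^*_i$. Its live elements are the elements of $N_i$ which are
live in all $S_j$, $j\ge i$. For $i\le j$ we have
$\Gamma^*_j\cap N_i=\Gamma^*_i$, and \ref{extension} gives
$S^*_i\subseteq S^*_j$. The clauses of \ref{scaffold} pass to unions of chains.
So $S^*=\bigcup_iS^*_i$ is a scaffold over $\bigcup_i(Z_i|\Gamma^*_i)$, and the
latter is in $\cU$ by admissibility. Its order $\Gamma^*$ may be ill-founded.
Let $W$ be the largest well ordered initial segment of $\Gamma^*$, and put
\[
S=S^*|W.
\]
Then $S$ satisfies \ref{class}(i). We show that it represents $V(M)$.

\smallskip\noindent\emph{Clause (ii).} The subgroup $D=\bigcup_iD(A_i)$ of $A$
is divisible. The quotient $A/D$ is the direct limit of the groups
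$\bar A_i=H(S_i)$, whose connecting maps send $[c]$ to $[c]$. The homomorphisms
\[
H(S_i)\to H(S^*_i)\to H(S^*),\qquad[c]\mapsto[c],
\]
are compatible, so they induce a homomorphism $A/D\to H(S^*)$. To see that it
has an inverse we check the relations of $H(S^*)$ in the direct limit. If $c$
is not live in $S^*$, then $c\in N_j\setminus L_j$ for some $j$, and $[c]=0$ in
$H(S_j)$. If $c$ is live in $S^*$, its relation already holds in every $H(S_i)$
with $c\in N_i$. So $A/D\cong H(S^*)$. By \ref{groups}(2) and \ref{H}(3),
\[
\bar A\cong\overline{A/D}\cong\overline{H(S^*)}\cong H(S),
\]
and this isomorphism takes $f_g(c)$ to $[c]$.

\smallskip\noindent\emph{Clause (iii).} Let $x,\bar y$ be from $N_i$. Since
$V(M_i)\le V(M)$, the element $f_R(x,\bar y)$ is $f_g(x)$ if $R(x,\bar y)$ holds
in $S_i$, and is $0$ otherwise. If $x$ is live in $S$, then $R(x,\bar y)$ has
the same truth value in $S_i$ and in $S$, as required. If $x$ is not live in
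$S$, then $R(x,\bar y)$ fails in $S$, and $f_R(x,\bar y)=0$ because $f_g(x)=0$.

\smallskip\noindent\emph{Clause (iv).} Suppose $\Top(\gamma)$ holds in $S$.
Discarding an initial part of the chain, we may assume $\gamma\in N_0$. Then
for each $i$, $\Top(\gamma)$ holds in $S_i$ and $\gamma\in\Gamma^*_i$. As
$\gamma$ is the greatest element of $\Gamma_i$, we get $S^*_i=S_i$. Also
$\gamma\in W$ is the greatest element of $\Gamma^*$, so $S=S^*=\bigcup_iS_i$.
By (iv) for the $S_i$ we have $\nu(S)=0$ and $D=0$. Hence $A\cong H(S)$, which
is reduced by \ref{H}(3).
\eop{unions}

\noindent{\sc Proof of \ref{repr}}\hspace{0.2in}
We verify the hypotheses of \ref{tidy}. The class $\cK_\cU$ is closed under
isomorphisms, and under unions of chains by \ref{unions}. The system of a blank
model is represented by the scaffold with $L=\emptyset$.

Let $M\in\cK_\cU$, with $V(M)$ represented by $S$, and let $Y\subseteq M$. Take
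$X\prec H(\chi)$ of cardinality $|Y|+\aleph_0$ which includes $Y$ and has as
elements $M$, $S$ and the sentence defining $\cU$. Then $S\cap X$ is a scaffold
over $Z\cap X$, a well ordered member of $\cU$. By \ref{H}(1),
$H(S\cap X)=H(S)\cap X$. So by \ref{models}(4) the scaffold $S\cap X$ satisfies
(i)--(iii) for $V(M\cap X)$, and it inherits (iv). Thus $M\cap X\in\cK_\cU$, and
$\cK_\cU$ is a tidy AEC.

Attach to $M$ the isomorphism type of the graded structure $Z$ and the cardinals
$\nu(S)$ and $d(A)$. These are invariants of $M$. They determine $M$ up to
isomorphism: the first two determine the scaffold; an isomorphism of scaffolds
induces an isomorphism of the groups $\bar A$ respecting all the $f_s$; this
lifts to the groups $A$ by \ref{groups}(2); and \ref{models}(1) applies. Every
triple $(Z,\nu,d)$ with $Z\in\cU$ well ordered occurs, subject only to (iv):
take $A=H(S)\oplus\mathbb Z(p^\infty)^{(d)}$. The model has cardinality
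$|Z|+\nu+d+\aleph_0$.

Let $\lambda=\aleph_\alpha$. The closed structures contribute $c_\cU(\lambda)$
models of cardinality $\lambda$. Each open one of cardinality $\le\lambda$
contributes at least one and at most $|\alpha|+\aleph_0$. The structures with
empty relations show that $o_\cU(\lambda)\ge|\alpha|+\aleph_0$. So the open
structures contribute $o_\cU(\lambda)$ models in all.
\eop{repr}

\section{The number of models}

We now choose the class $\cU$ in three ways. To get closure under unions we use
the usual expansion by definitions.

\begin{fact}\label{morley}
For every sentence $\varphi$ of $L_{\omega_1,\omega}$ in a countable relational
vocabulary there is a sentence $\varphi^+$ of $L_{\omega_1,\omega}$, in a larger
countable relational vocabulary, such that $\varphi^+$ implies $\varphi$, every
model of $\varphi$ has a unique expansion to a model of $\varphi^+$, and the
models of $\varphi^+$ are closed under unions of chains.
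\end{fact}

Indeed, name every formula of a countable fragment containing $\varphi$ by a
new predicate. Chains of the expanded models are then elementary for the
fragment. Below, functions are always represented by their graphs.

Let $\psi$ be a sentence of $L_{\omega_1,\omega}$ in a countable vocabulary
containing a unary $U$ and a binary $<$. Write $I_\wo(\lambda,\psi)$ for the
number of isomorphism types of models of $\psi$ of cardinality $\lambda$ in
which $<$ is a well ordering of $U$.

\begin{theorem}\label{universal}
For every such $\psi$ there is a tidy AEC $\cK$ with
\[
I(\lambda,\cK)=\lambda^++I_\wo(\lambda,\psi)\quad\mbox{ for every }\lambda.
\]
\end{theorem}

\Proof We may assume that $\psi$ has only infinite models, and says that $<$
is a linear ordering of $U$. Let $\sigma$ consist of $\ge$, $\Top$ and the
symbols $R$ of $\psi^+$, each given an additional first argument. Let $\cU$
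consist of the graded structures of the following two kinds.
\begin{itemize}
\item $Z$ is open and all the relations $R$ are empty.
\item $\Top(\gamma)$ holds, all tuples in the relations $R$ begin with $\gamma$,
and the $R(\gamma,\cdot)$ are relations on $Z\setminus\{\gamma\}$ making it a
model of $\psi^+$ in which $(U,<)$ is the ordered set $\Gamma\setminus\{\gamma\}$.
\end{itemize}
A proper truncation of a member of $\cU$ is of the first kind. In a chain from
$\cU$, either all members are open, or from some point on all are closed with
the same top element; in the second case we apply \ref{morley}. So $\cU$ is
admissible. An open well ordered member is determined by the order type of
$\Gamma$ and the cardinality of $Z\setminus\Gamma$, so
$o_\cU(\lambda)=\lambda^+$. Clearly $c_\cU(\lambda)=I_\wo(\lambda,\psi)$. Apply
\ref{repr}.
\eop{universal}

Taking for $\psi$ a sentence with no models, we get:

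\begin{conclusion}\label{plus}
There is a tidy AEC with exactly $\lambda^+$ models, up to isomorphism, in
every infinite cardinal $\lambda$.
\end{conclusion}

Next we bound the length of $\Gamma$. A sentence of $L_{\omega_1,\omega}$ with
an uncountable well ordered model also has ill-founded ones. By \ref{repr}
these no longer matter, and the bound can be very large.

\begin{definition}\label{bounded}
{\rm Let $\varphi$ be a sentence of $L_{\omega_1,\omega}$ whose vocabulary
contains $<$.
\begin{enumerate}
\item $\delta(\varphi)$ is the least ordinal $\gamma$ such that $(\gamma+1,<)$
has no expansion to a model of $\varphi$; it is $\infty$ if there is no such
ordinal.
\item Give each symbol $R$ of $\varphi^+$ other than $<$ an additional first
argument. A graded structure with these relations is \emph{$\varphi$-bounded}
if for every $\gamma\in\Gamma\setminus\Top$ the $R(\gamma,\cdot)$ are relations
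on $\{\eta\in\Gamma:\eta\le\gamma\}$ which expand this ordered set to a model
of $\varphi^+$, while for $\gamma\in\Top$ they are empty.
\end{enumerate}}
\end{definition}

Being $\varphi$-bounded is expressible in $L_{\omega_1,\omega}$. It is preserved
by truncations and, by \ref{morley}, by unions of chains. In well ordered
$\varphi$-bounded structures, the possible order types of $\Gamma\setminus\Top$
are exactly the ordinals $\le\delta(\varphi)$.

\begin{example}\label{examples}
{\rm In both sentences below, $\gamma$ denotes the last element of the order,
and an element is identified with its set of predecessors.
\begin{enumerate}
\item Let $\varphi_1$ say: either $\gamma$ is countable (as witnessed by
countably many unary predicates), or there are $\mu<\gamma$, an extensional
relation $\varepsilon$ on $\gamma$, and a function $\rho:\gamma\to\mu$ such that
$x\,\varepsilon\,y$ implies $\rho(x)<\rho(y)$. Then
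$\delta(\varphi_1)=\delta_*$.
\item Let $\varphi_2$ allow a third alternative: there is a cofinal map from
some $\mu<\gamma$ into $\gamma$. Then $\delta(\varphi_2)$ is the first strongly
inaccessible cardinal, or $\infty$ if there is none.
\end{enumerate}}
\end{example}

To check this, note that the second alternative of $\varphi_1$ can be met iff
$|\gamma|\le|V_\mu|$ for some $\mu<\gamma$. One direction is the Mostowski
collapse. For the other, enumerate $V_\mu$ in order of rank; the first
$|\gamma|$ elements form a transitive set. If $\gamma$ is not a cardinal we can
take $\mu=|\gamma|$. If $\gamma$ is an uncountable cardinal, then
$\sup_{\mu<\gamma}|V_\mu|=\beth_\gamma$ and the supremum is not attained; so a
suitable $\mu$ exists iff $\gamma<\beth_\gamma$. This gives (1). Part (2)
follows, as the strongly inaccessible cardinals are the regular fixed points of
the beth function.

\begin{theorem}\label{depth}
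For every $\varphi$ as in \ref{bounded} there is a tidy AEC $\cK^\varphi$ such
that:
\begin{enumerate}
\item if $\delta=\delta(\varphi)$ is an infinite cardinal, then for all
$\alpha\ge\delta$
\[
\min\{2^{\aleph_\alpha},\beth_\delta(|\alpha|)\}\ \le\
I(\aleph_\alpha,\cK^\varphi)\ \le\ \beth_{\delta+2}(|\alpha|);
\]
\item if $\delta(\varphi)=\infty$, then $I(\lambda,\cK^\varphi)=2^\lambda$ for
every $\lambda$.
\end{enumerate}
\end{theorem}

\Proof Let $\cU$ consist of the open $\varphi$-bounded structures with one more
ternary relation $E$, such that $E_\gamma=E(\gamma,\cdot,\cdot)$ is an
equivalence relation on $Z$ for each $\gamma\in\Gamma$, and
$E_\eta\subseteq E_\gamma$ for $\eta\le\gamma$. This class is admissible. Let
$\cK^\varphi=\cK_\cU$. Fix $\lambda=\aleph_\alpha$ and let
$\kappa=|\alpha|+\aleph_0$, the number of cardinals $\le\lambda$. By \ref{repr}
we have to estimate $o_\cU(\lambda)$. Given increasing equivalence relations
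$\langle E_\eta:\eta<\xi\rangle$, write $E_{<\xi}$ for their union, or for
equality if $\xi=0$.

\smallskip\noindent\emph{The upper bound.} Here $\kappa=|\alpha|\ge\delta$.
There are at most $2^\delta$ possibilities for $\Gamma$ with the relations from
\ref{bounded}. Fix one, and identify $\Gamma$ with an ordinal $\beta\le\delta$.
Colour each point of $\Gamma$ by itself, and the other points of $Z$ by one
further colour. Put $E_\beta=Z\times Z$. For $\xi\le\beta+1$ let $s_\xi$ be the
number of possible isomorphism types of an $E_{<\xi}$-class of cardinality
$\le\lambda$, taken with its colours and the relations $E_\eta$ $(\eta<\xi)$.

Let $C$ be such a class and $x\in C$. For $\eta<\xi$, a \emph{piece of level
$\eta$} is an $E_{<\eta}$-class which lies in the $E_\eta$-class of $x$ and does
not contain $x$. The pieces partition $C\setminus\{x\}$. Suppose $y$ lies in a
piece of level $\eta$, and $z$ is $x$ or lies in a different piece of level
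$\le\eta$. Then $y\,E_\zeta\,z$ iff $\zeta\ge\eta$. So $C$ is determined by the
colour of $x$ and the number of pieces of each level and isomorphism type.
Therefore
\[
s_\xi\le\kappa\cdot\prod_{\eta<\xi}\kappa^{s_\eta},
\]
and by induction $s_\xi\le\beth_{\xi+1}(\kappa)$. The whole of $Z$ is one
$E_{<\beta+1}$-class. Hence
$o_\cU(\lambda)\le2^\delta\cdot\beth_{\delta+2}(\kappa)=\beth_{\delta+2}(\kappa)$.

\smallskip\noindent\emph{The lower bound.} For $\xi<\lambda^+$ let $n_\xi$ be
the number of isomorphism types of structures
$(Y,\langle E_\eta:\eta<\xi\rangle)$, where $0<|Y|\le\lambda$ and the $E_\eta$
are increasing equivalence relations. We show by induction that
\[
n_\xi\ge\min\{2^\lambda,\beth_\xi(\kappa)\}.
\]
We have $n_0=\kappa$. Let $\xi>0$ and $m=\sup_{\eta<\xi}n_\eta$. A structure
counted by $n_\eta$, $\eta<\xi$, can be expanded by putting $E_\zeta=Y\times Y$
for $\eta\le\zeta<\xi$. So at least $m$ of the types counted by $n_\xi$ consist
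of a single $E_{<\xi}$-class. Choose $\min\{m,\lambda\}$ of them. The disjoint
unions of distinct nonempty subfamilies are not isomorphic, so
$n_\xi\ge2^{\min\{m,\lambda\}}$. If $m\ge\lambda$ we are done. Otherwise the
induction hypothesis gives $m\ge\beth_\eta(\kappa)$ for all $\eta<\xi$, and so
$2^m\ge\beth_\xi(\kappa)$.

Now let $\beta\le\delta(\varphi)$ and $\beta<\lambda^+$. To a structure counted
by $n_\beta$ add a disjoint copy $\Gamma$ of $\beta$, with fixed relations as
in \ref{bounded}, and let each new point be alone in its $E_\eta$-class for all
$\eta$. Since $\beta$ is rigid, non-isomorphic structures give non-isomorphic
members of $\cU$. Thus $o_\cU(\lambda)\ge n_\beta$. For (1) take $\beta=\delta$.
For (2) take $\beta=\lambda+1$, and recall that a countable vocabulary admits at
most $2^\lambda$ structures of cardinality $\lambda$ up to isomorphism.
\eop{depth}

\begin{theorem}\label{independent}
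\begin{enumerate}
\item If $2^{\aleph_\alpha}>\beth_{\delta_*+2}(|\alpha|)$ for some
$\alpha\ge\delta_*$, then {\rm(MG)} fails for a tidy AEC.
\item Assume GCH. Let $\delta$ be $\delta_*$, or the first strongly inaccessible
cardinal if there is one. Then for some tidy AEC $\cK$ and arbitrarily large
$\alpha$,
\[
\beth_\delta(|\alpha|)\le I(\aleph_\alpha,\cK)\le\aleph_\alpha.
\]
So {\rm(MG)} fails, and still fails if its bound is raised to
$\beth_{\delta'}(|\alpha|+\aleph_0)$ for any $\delta'<\delta$.
\item If ZFC is consistent, then {\rm(MG)} is independent of ZFC.
\end{enumerate}
\end{theorem}

\Proof 1) Let $\cK=\cK^{\varphi_1}$ and $\delta_0=(2^{\aleph_0})^+$. We have
$\delta_0<\delta_*$, so $\aleph_\alpha\ge\delta_*>\beth_{\delta_0}$. By
\ref{examples}(1) and \ref{depth},
\[
\beth_{\delta_0}(|\alpha|)<\beth_{\delta_*}(|\alpha|)\le I(\aleph_\alpha,\cK)
\le\beth_{\delta_*+2}(|\alpha|)<2^{\aleph_\alpha}.
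\]
So the hypothesis of (MG) holds with $\lambda=\aleph_\alpha$, and its conclusion
fails at the same cardinal.

2) Let $\kappa=\aleph_\beta\ge\delta$ and $\alpha=\kappa+\delta+2$ (ordinal sum).
Then $|\alpha|=\kappa$, and by GCH
$\beth_{\delta+2}(\kappa)=\aleph_{\beta+\delta+2}\le\aleph_\alpha$. Apply
\ref{depth} to $\varphi_1$ or $\varphi_2$.

3) By part (2), (MG) fails in $L$. By Easton's theorem \cite{Ea} it is
consistent that $2^\kappa=\aleph_{\kappa^+}$ for every regular $\kappa$; this
function is increasing and its value at $\kappa$ has cofinality $>\kappa$.
Assume this holds, let $\alpha$ be an ordinal, and put
$\mu=|\alpha|+\aleph_0$. Then
$\aleph_\alpha<\aleph_{\mu^{++}}=2^{\mu^+}\le\beth_2(\mu)$. So for every AEC
$\cK$, with $\delta=(2^{LS(\cK)})^+$,
\[
I(\aleph_\alpha,\cK)\le2^{\aleph_\alpha+LS(\cK)}\le\beth_3(\mu)+2^{LS(\cK)}
\le\beth_\delta(\mu).
\]
Thus (MG) holds there, for the trivial reason that its conclusion always does.
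\eop{independent}

One might try to keep the dichotomy by giving up all control of $\delta$. The
class from \ref{plus} prevents this.

\begin{conclusion}\label{weak}
Assume $2^\kappa=\kappa^{++}$ for every regular $\kappa$ (which is consistent,
by \cite{Ea}). Then there is a tidy AEC $\cK$ for which both of the following
fail:
\begin{description}
\item[(a)] $I(\lambda,\cK)=2^\lambda$ for all large enough $\lambda$;
\item[(b)] for some ordinal $\delta$,
$I(\aleph_\alpha,\cK)\le\beth_\delta(|\alpha|)$ for all large enough $\alpha$.
\end{description}
\end{conclusion}

\Proof Take $\cK$ from \ref{plus}. Then $I(\lambda,\cK)<2^\lambda$ for every
regular $\lambda$. For every infinite $\mu$ we have
$2^\mu\le2^{\mu^+}=\mu^{+3}$. By induction on $\delta$ it follows that
$\beth_\delta(\aleph_\beta)\le\aleph_{\beta+\omega\cdot\delta}$. Given $\delta$,
let $\kappa\ge|\delta|$ be any infinite cardinal and
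$\alpha=\kappa+\omega\cdot\delta$. Then
$\beth_\delta(|\alpha|)\le\aleph_\alpha<I(\aleph_\alpha,\cK)$.
\eop{weak}

Our last theorem needs no assumption on cardinal arithmetic.

\begin{theorem}\label{drop}
Let $\delta$ be $\delta_*$, or the first strongly inaccessible cardinal if there
is one, and let $\mu=2^\delta$. There is a tidy AEC $\cK$ with
\[
I(\mu,\cK)=2^\mu\quad\mbox{ and }\quad 1\le I(\mu^+,\cK)\le\mu.
\]
\end{theorem}

\Proof By \ref{examples} choose $\varphi$ with $\delta(\varphi)=\delta$. Let
$\cU$ consist of the $\varphi$-bounded structures with one more ternary relation
$B$, subject to the following. If $B(\gamma,z,\eta)$, then $\Top(\gamma)$ and
$\eta\in\Gamma\setminus\{\gamma\}$. If $\Top(\gamma)$, then the sets
\[
B_z=\{\eta:B(\gamma,z,\eta)\}\qquad(z\in Z)
\]
are pairwise distinct. In a proper truncation $B$ is empty, and distinctness of
the $B_z$ passes to unions of chains. So $\cU$ is admissible. Let $\cK=\cK_\cU$.

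In a closed well ordered member of $\cU$, the $B_z$ are distinct subsets of a
well ordering of type $\le\delta$. So $|Z|\le\mu$, and $c_\cU(\mu^+)=0$. On the
other hand every family of $\mu$ subsets of $\delta$ occurs as $\{B_z:z\in Z\}$
with $\Gamma=\delta+1$, and the family is an isomorphism invariant of $Z$. So
$c_\cU(\mu)=2^\mu$.

An open well ordered member is determined by the structure on $\Gamma$, for
which there are at most $2^\delta=\mu$ possibilities, and by the cardinal
$|Z\setminus\Gamma|$. There are at most $\mu$ cardinals $\le\mu^+$. Hence
$1\le o_\cU(\mu)\le o_\cU(\mu^+)\le\mu$. Apply \ref{repr}.
\eop{drop}

\begin{discussion}
{\rm 1) The dividing line.}
\end{discussion}

The class $\cK^{\varphi_2}$ is defined without parameters. If there is no
strongly inaccessible cardinal, it has $2^\lambda$ models in every $\lambda$.
If there is one and GCH holds, it has at most $\lambda$ models in arbitrarily
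large $\lambda$. So, even under GCH, whether a given tidy AEC has the maximal
spectrum can depend on the existence of large cardinals.

\medskip\noindent 2) Weaker statements.

\medskip
In \cite[\S1A]{Sh893} Shelah allows ``many models'' to be read either as
$2^\lambda$ or as at least $\lambda^+$. By \ref{plus} and \ref{weak}, only the
second reading can lead to a theorem of ZFC. We do not decide whether every AEC
either has at least $\lambda^+$ models in all large enough $\lambda$ or
satisfies clause (b) of \ref{weak}. If this is true, then by
\ref{independent}(2) the ordinal $\delta$ there may have to be as large as an
inaccessible cardinal. Nor do we decide whether the spectrum of every AEC is
\emph{eventually} non-decreasing. By \ref{universal}, a positive answer would
apply to all the functions $\lambda^++I_\wo(\lambda,\psi)$.

\medskip\noindent 3) Theories in $L_{\kappa,\omega}$.

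\medskip
That a tower is standard is an existential second order statement. It survives
unions of chains by \ref{towers}(3), which is all that an AEC requires, but we
have no axiomatization of our classes in any $L_{\kappa,\omega}$. So the results
here do not settle the main gap for theories in $L_{\kappa,\omega}$, or for
uncountable first order theories. They do show that a proof of it must use more
than the AEC axioms, amalgamation, tameness and stability.

\end{document}
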